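\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Groups that cannot prove exponent two]{Groups of bounded exponent and symmetric groups cannot prove exponent two for matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Cohn--Umans approach, a bound on the matrix multiplication exponent $\omega$ comes from a finite group whose group algebra contains large matrix products. Blasiak, Church, Cohn, Grochow, and Umans showed that $\omega=2$ cannot be reached in nilpotent groups of bounded exponent with suitably distributed $p$-degrees, or with three Young subgroups of a symmetric group. They proposed a conjecture on slice rank extending each result.

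We prove both conjectures:
\begin{enumerate}
\item Every finite group $G$ of exponent at most $m$ has slice rank at most $3|G|^{1-\ep(m)}$ in a suitable characteristic, where $\ep(m)>0$. The main step shows that a $p$-group of bounded exponent has a characteristic subgroup of bounded class and polynomial size.
\item The group $S_n$ has slice rank at most $n!/e^{\Omega(\sqrt n)}$ in characteristic $2$. The main step is a concentration inequality for the Khovanov--Lauda--Rouquier grading.
\end{enumerate}
It follows that no simultaneous triple product construction in groups of bounded exponent, symmetric groups, alternating groups, or direct products of these can prove $\omega=2$.
\end{abstract}

\maketitle

\section{Introduction}

The exponent $\omega$ is the infimum of those $\tau$ for which $O(n^\tau)$ arithmetic operations suffice to multiply two $n\times n$ matrices. Cohn and Umans \cite{CU} introduced a way to bound $\omega$ using a finite group $G$. In the general form of \cite{CKSU}, its input is a collection of subsets of $G$ with the simultaneous triple product property (STPP), and its output is an inequality involving $\omega$ and the character degrees of $G$. A basic problem is to decide in which groups this inequality can force $\omega=2$.

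The solution of the cap set problem \cite{CLP,EG}, in its formulation through slice rank \cite{Tao}, was used in \cite{BCCGNSU} to exclude abelian groups of bounded exponent. Blasiak, Church, Cohn, Grochow, and Umans \cite[Theorem~3.19]{BCCGU} extended this to nilpotent groups of bounded exponent, provided that the $p$-degrees of the Sylow subgroups have either bounded variance or linear expectation. They also excluded triples of Young subgroups of $S_n$. In \cite[Section~5]{BCCGU} they asked whether the hypothesis on $p$-degrees can be removed and whether solvable groups can be handled, and they formulated a strongest conjecture in each of the two directions.

We prove these two conjectures.
\begin{enumerate}
\item Every finite group $G$ of exponent at most $m$ has slice rank at most $3|G|^{1-\ep(m)}$ (Theorem~\ref{thm:main}). Neither nilpotence nor solvability is assumed, and there is no condition on $p$-degrees. For a class of groups closed under subgroups, bounded exponent is also necessary for such a bound.
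\item The slice rank of $S_n$ is at most $n!/e^{\Omega(\sqrt n)}$ (Theorem~\ref{thm:sym}).\footnote{The conjecture is printed in \cite{BCCGU} with the bound $n!^{1/2}/e^{O(\sqrt n)}$. The surrounding discussion shows that the bound above is intended; the triangle construction of \cite{CU} already forces slice rank $n!^{1-o(1)}$.} The saving is a fixed power of the number of conjugacy classes, which is what the application to $\omega$ requires.
\end{enumerate}
Corollary~\ref{cor:omega} combines these results into a barrier for arbitrary STPP constructions in any direct product of a group of bounded exponent with symmetric and alternating groups.

\subsection{Techniques}

As in \cite{BCCGU}, we bound slice rank by finding a filtration of a modular group algebra in which the degree is concentrated. The new ingredients are the choice of filtration and the proof of concentration.

For a $p$-group of bounded exponent we do not try to control the $p$-degrees. We pass instead to a large characteristic subgroup of bounded class (Theorem~\ref{thm:structure}). It is found by maximizing a quantity that balances the order of a subgroup against its socle series on a module, in the spirit of the measuring argument of Chermak and Delgado \cite{CD}. If the socle series of the maximizer were long, the exponent law would let us increase this quantity. The generalized Fitting subgroup then takes us to arbitrary groups. Only this last step uses the classification of finite simple groups.

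For $S_n$ we use the Khovanov--Lauda--Rouquier grading constructed by Brundan and Kleshchev \cite{BK1}. Its degrees are given by a statistic on standard tableaux. We express the exponential moments of this statistic in fermionic Fock space and bound them by an energy estimate.

\subsection{Related work}

The use of ideals in modular group algebras for such problems goes back to Petrov \cite{Petrov}. Sawin \cite{Sawin} obtained exponential savings for powers of a fixed group, and for groups with a normal subgroup that is a power of a fixed simple group. Proposition~\ref{prop:components} is a variant of his result that allows central products. The passage from a normal subgroup to the whole group appears in \cite{BCCGU,Sawin} and is credited in \cite{Sawin} to Umans. Pratt \cite{Pratt} showed that $\mathrm{PSL}_2(p)$ has slice rank proportional to its order over every field.

Blasiak, Cohn, Grochow, Pratt, and Umans \cite{BCGPU} excluded constructions with a single triple in groups of Lie type. Their quasirandomness bound saves only a power of $n$ in $S_n$. A recent preprint \cite{OAI} gives $\omega\le 9/4$; see \cite{AVZ} for an exposition. Our results concern what the STPP inequality can certify, and do not depend on the value of $\omega$.

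The closest precursor of Proposition~\ref{prop:module} that we know is the theorem of Halasi, Podoski, Pyber, and Szab\'o \cite{HPPS} that a commutative algebra of $n\times n$ matrices contains a zero algebra of codimension at most $n$. Eberhard and Sabatini \cite{ES} record the question of whether every $p$-group has an abelian section of polynomial size. Theorem~\ref{thm:structure} gives a positive answer for each fixed exponent.

\section{Preliminaries}

All groups are finite, and $k(G)$ is the number of conjugacy classes of $G$.

\subsection{The group-theoretic approach}

\begin{definition}[\cite{CKSU}]
Nonempty subsets $S_i,T_i,U_i$ of $G$ satisfy the \emph{STPP} if, for $s\in S_i$, $t\in T_i$, $t'\in T_j$, $u\in U_j$, $u'\in U_k$, and $s'\in S_k$, the equation
$(s^{-1}t)(t'^{-1}u)(u'^{-1}s')=1$
forces $i=j=k$, $s=s'$, $t=t'$, and $u=u'$.
\end{definition}

If $d_1,\dots,d_{k(G)}$ are the degrees of the irreducible complex characters of $G$, then by \cite{CKSU} the inequality
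\begin{equation}\label{eq:stpp}
\sum_i (|S_i||T_i||U_i|)^{\tau/3}\le \sum_j d_j^{\tau}
\end{equation}
holds at $\tau=\omega$. A construction that satisfies \eqref{eq:stpp} for every $\tau\in[2,2+\delta]$ therefore cannot prove $\omega<2+\delta$.

\subsection{Slice rank}

The \emph{slice rank} $\sr(T)$ of a $3$-tensor is the least $r$ such that, after changing bases on the three axes, one can mark $r$ indices in total so that every nonzero entry has a marked index. It does not increase under restriction. If $T'$ has side $D$, then $\sr(T\otimes T')\le D\sr(T)$.

Let $M_G(x,y,z)$ be $1$ if $xyz=1$ and $0$ otherwise. Up to relabeling, this is the multiplication tensor of the group algebra. We write $\sr(G)$ for the minimum of $\sr(M_G)$ over all algebraically closed fields. A \emph{multiplicative matching} is a list of triples $(x_i,y_i,z_i)$ in $G$ with $x_iy_jz_k=1$ exactly when $i=j=k$. Its length is at most $\sr(G)$ \cite{Tao}.

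\begin{proposition}[{\cite[Proposition~3.2 and Corollary~B.7]{BCCGU}}]\label{prop:known}
Let $\F$ be algebraically closed.
\begin{enumerate}
\item If $A,A'$ are subspaces of $\F[G]$ with $A\cdot A\subseteq A'$, then $\sr(M_G)\le 2\codim A+\dim A'$.
\item A direct sum of $D$ copies of the matrix multiplication tensor $\ip{v,v,v}$ has slice rank $Dv^2$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:product}
If $T_j$ has side $D_j$ and $\sr(T_j)\le\delta_jD_j$ with $\delta_j\le1$, then $\sr(\bigotimes_jT_j)\le 3\prod_j(2\delta_j^{1/3}D_j)$.
\end{lemma}

\begin{proof}
Mark indices for each $T_j$. A nonzero entry of the product determines, for each axis, the set of $j$ at which its index is marked. These three sets cover all $j$, so one of them, say $S$, satisfies $\prod_{j\in S}\delta_j\le\prod_j\delta_j^{1/3}$. For a given axis and a given $S$, the proportion of indices marked throughout $S$ is at most $\prod_{j\in S}\delta_j$. Now sum over the axes and over all such $S$.
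\end{proof}

\section{Ruling out all groups of bounded exponent}

\begin{theorem}[Main theorem for bounded exponent]\label{thm:main}
For each $m\ge2$ there is $\ep(m)>0$ such that every group $G$ of exponent at most $m$ satisfies
\[\sr(G)\le 3|G|^{1-\ep(m)}.\]
For nilpotent groups one can take $\ep(m)=1/(18m^4\ln m)$.
\end{theorem}

Applying the theorem to powers of $G$ shows that multiplicative matchings in $G$ have length at most $|G|^{1-\ep(m)}$. Cyclic groups have full slice rank \cite[Theorem~B.8]{BCCGU}. Hence a subgroup-closed class satisfies $\sr(G)=O(|G|^{1-\ep})$ for some $\ep>0$ if and only if it has bounded exponent.

Most of the work goes into the following structural statement.

\begin{theorem}\label{thm:structure}
A $p$-group $P$ of exponent dividing $q=p^e$, where $e\ge1$, has a characteristic subgroup of nilpotency class at most $2eq$ and order at least $|P|^{1/q^2}$.
\end{theorem}

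We first solve a linear version of the problem and deduce Theorem~\ref{thm:structure}. We then turn large normal subgroups into slice rank bounds.

\subsection{The linearized exponent law}

In this subsection $L,V_0,\dots,V_q$ are finite-dimensional vector spaces over $\F_p$ with $V_q\ne0$. We are given bilinear maps $L\times V_j\to V_{j-1}$, written $(x,v)\mapsto xv$, such that
\begin{equation}\label{eq:law}
\sum_{\pi\in S_q}x_{\pi(1)}\cdots x_{\pi(q)}v=0\qquad(x_1,\dots,x_q\in L,\ v\in V_q).
\end{equation}
A \emph{null chain} consists of subspaces $L'\le L$ and $W_j\le V_j$ with $W_0=0$ and $L'W_j\subseteq W_{j-1}$ for $1\le j\le q$.

The first lemma combines the classical perturbation of a map of maximal rank \cite{Flanders} with the staircase substitution familiar from the theory of polynomial identities.

\begin{lemma}\label{lem:chain}
There is a null chain with $\codim L'<\sum_j\dim W_j$.
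\end{lemma}

\begin{proof}
Extend scalars to the infinite field $\F_p(z)$. Since \eqref{eq:law} is multilinear, it remains true. Put $L_q=L$ and $W_q=V_q$. For $j=q,\dots,1$, choose $v_j\in W_j$ maximizing $\dim L_jv_j$, and put
\[W_{j-1}=L_jv_j,\qquad L_{j-1}=\{x\in L_j:xv_j=0\}.\]

We claim that $L_{j-1}W_j\subseteq W_{j-1}$. Suppose that $x\in L_{j-1}$ and $w\in W_j$ have $xw\notin W_{j-1}$. Choose $y_1,\dots,y_r\in L_j$ such that the $y_iv_j$ form a basis of $W_{j-1}$. For all but finitely many scalars $c$, the $r+1$ vectors $y_i(v_j+cw)$ and $x(v_j+cw)=cxw$ are independent. This contradicts the choice of $v_j$.

Next let $v_0\in W_0$ be arbitrary, and choose $x_j\in L_j$ with $x_jv_j=v_{j-1}$ for $1\le j\le q$. We have $x_iv_j=0$ whenever $i<j$. In \eqref{eq:law} with $v=v_q$, a nonzero term must therefore apply $x_q$ first, then $x_{q-1}$, and so on. The sum equals $v_0$, and so $W_0=0$. Thus $L'=L_0$ gives a null chain with
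\[\codim L'=\sum_{j<q}\dim W_j<\sum_{j\le q}\dim W_j.\]

It remains to descend to $\F_p$. For an $\F_p$-space $X$ and a subspace $Y\le X\otimes\F_p(z)$, the module $Y\cap X[z]$ is a direct summand of $X[z]$, because the quotient is torsion-free. Its image under $z\mapsto0$ therefore has dimension $\dim Y$. Applying this operation to $L'$ and the $W_j$ preserves both dimensions and inclusions.
\end{proof}

To obtain normal subgroups we need an invariant null chain. We use the uniqueness of an optimal weighting, as in Kempf's theory of instability \cite{Kempf}.

\begin{lemma}\label{lem:invariant}
Suppose that a group $\Gamma$ acts linearly on $L$ and the $V_j$, with $g(xv)=(gx)(gv)$. Then there is a $\Gamma$-invariant null chain with $\codim L'<\sum_j j\dim W_j$.
\end{lemma}

\begin{proof}
A \emph{weighting} of a vector space is a function of the form $u(\sum c_ib_i)=\min\{\lambda_i:c_i\ne0\}$, with $u(0)=\infty$, where $(b_i)$ is a basis and the $\lambda_i$ are real. We call this basis \emph{adapted}. The multiset of \emph{weights} $\lambda_i$ is determined by $u$. Any two flags have a common adapted basis, and hence so do any two weightings.

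Call a choice $u$ of weightings of $L,V_0,\dots,V_q$ \emph{admissible} if the weights are nonpositive on $L$, nonnegative on each $V_j$, and zero on $V_0$, and if
\[u(xv)\ge u(x)+u(v)\qquad(x\in L,\ v\in V_j,\ j\ge1).\]
It suffices to check this inequality for $x$ and $v$ in adapted bases. Let $f(u)=\sum(\lambda-\lambda^2)$, summed over the weights of all the spaces.

Take the null chain of Lemma~\ref{lem:chain} and a small $\delta>0$. Give weight $0$ to $L'$ and $-\delta$ to a complement, and give weight $\delta$ to $W_j$ and $0$ to a complement. This choice is admissible and has $f>0$. Moreover, $f$ attains a maximum: there are finitely many choices of bases, for each of them the admissible weights form a closed set, and $f\to-\infty$ at infinity.

The maximizer is unique. Indeed, given distinct admissible $u$ and $u'$, average their weights in common adapted bases to obtain $u''$. Then $u''\ge(u+u')/2$ pointwise, with equality on basis vectors, so $u''$ is admissible. Strict concavity gives $f(u'')>(f(u)+f(u'))/2$.

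The maximizer $u$ is therefore $\Gamma$-invariant, and its weights have positive sum. For each $\tau>0$, the subspaces
\[L'(\tau)=\{x\in L:u(x)\ge-\tau\},\qquad W_j(\tau)=\{v\in V_j:u(v)>j\tau\}\]
form an invariant null chain. The integral
\[\int_0^\infty\Big(\sum_j j\dim W_j(\tau)-\codim L'(\tau)\Big)\,d\tau\]
equals the sum of all the weights, so its integrand is positive for some $\tau$.
\end{proof}

\subsection{Large subgroups of bounded class}

Write $I_K$ for the augmentation ideal of $\F_p[K]$.

\begin{proposition}\label{prop:module}
Let $P$ be a normal $p$-subgroup of a group $\Gamma$, of exponent dividing $q=p^e$, and let $V$ be a finite $\F_p[\Gamma]$-module. Then there is $K\le P$, normal in $\Gamma$, with
\[I_K^qV=0\qquad\text{and}\qquad |P:K|\le|V|^{q(q+1)/2}.\]
\end{proposition}

\begin{proof}
Put $U_j(K)=\{v\in V:I_K^jv=0\}$. Among the normal subgroups of $\Gamma$ contained in $P$, choose $K$ maximizing
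\[\Psi(K)=\log_p|K|+\sum_{j=1}^q j\dim U_j(K).\]
The index bound follows from $\Psi(K)\ge\Psi(P)$. Write $U_j=U_j(K)$, and suppose that $U_q\ne V$.

Let $V_j=U_{j+1}/U_j$ for $0\le j\le q$, and let $L=K/[K,K]K^p$. The $p$-group $K$ fixes a nonzero vector of $V/U_q$, so $V_q\ne0$. Since $gh-1\equiv(g-1)+(h-1)$ modulo $I_K^2$, the operators $g-1$ induce $\Gamma$-equivariant bilinear maps $L\times V_j\to V_{j-1}$. The identity $(g-1)^q=g^q-1=0$ gives $x^qV_q=0$ for every $x\in L$. This implies \eqref{eq:law}, because in noncommuting variables
\[\sum_{\pi\in S_q}x_{\pi(1)}\cdots x_{\pi(q)}=\sum_{S\subseteq\{1,\dots,q\}}(-1)^{q-|S|}\Big(\sum_{i\in S}x_i\Big)^q.\]

Take the null chain of Lemma~\ref{lem:invariant}. Let $K'$ be the preimage of $L'$ in $K$, which is normal in $\Gamma$, and let $\widetilde W_j$ be the preimage of $W_j$ in $U_{j+1}$. Then $\widetilde W_0=0$ and $I_{K'}\widetilde W_j\subseteq\widetilde W_{j-1}$. Hence $\widetilde W_j\subseteq U_j(K')$, and $\dim U_j(K')\ge\dim U_j+\dim W_j$. It follows that
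\[\Psi(K')-\Psi(K)\ge\sum_j j\dim W_j-\codim L'>0,\]
a contradiction.
\end{proof}

Let $\gamma_j$ denote the lower central series. We will twice use the following consequence of the three subgroups lemma: if $A$ and $K$ are normal subgroups and $[A,K,\dots,K]=1$ with $j$ copies of $K$, then $\gamma_j(K)$ centralizes $A$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By Thompson's critical subgroup theorem \cite[Theorem~5.3.11]{Gorenstein}, $P$ has a characteristic subgroup $D$ whose center $A$ satisfies $[D,P]\le A$ and $C_P(D)=A$. Apply Proposition~\ref{prop:module} with
\[\Gamma=P\rtimes\Aut(P),\qquad V=\bigoplus_{i=0}^{e-1}A^{p^i}/A^{p^{i+1}}.\]
The resulting subgroup $K$ is characteristic in $P$. Since $A$ acts trivially on $V$, we may replace $K$ by $KA$. Then $|V|=|A|\le|K|$, and so
\[|P|\le|K|^{1+q(q+1)/2}\le|K|^{q^2}.\]
Taking $eq$ successive commutators with $K$ kills $A$, and hence taking $eq+1$ kills $D$. Therefore $\gamma_{eq+1}(K)\le C_P(D)=A$, and $\gamma_{2eq+1}(K)=1$.
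\end{proof}

\subsection{Slice rank bounds from normal subgroups}

For a finite-dimensional algebra $B$ with Jacobson radical $J$, let $Y_B$ be the random variable with $\Pr[Y_B=i]=\dim(J^i/J^{i+1})/\dim B$. The next lemma is the method of \cite{BCCGU,Sawin} in the form we need.

\begin{lemma}\label{lem:normal}
Let $N\unlhd G$, let $\F$ be algebraically closed, and write $\F[N]$ as a direct sum of algebras $B$ that are permuted by $G$. Suppose that each $Y_B$ is distributed as a sum of independent variables with values in intervals $[0,c_i]$, and that its mean $\mu$ satisfies $2\mu^2/(9\sum c_i^2)\ge\sigma$. (Both $\mu$ and the $c_i$ may depend on $B$.) Then $\sr(G)\le3|G|e^{-\sigma}$.
\end{lemma}

\begin{proof}
In each $B$ take the ideal $J^{\lceil2\mu/3\rceil}$, and let $A$ be the sum of these ideals. Hoeffding's inequality bounds both $\Pr[Y_B<2\mu/3]$ and $\Pr[Y_B\ge4\mu/3]$ by $e^{-\sigma}$. Thus $\codim A$ and $\dim A^2$ are at most $|N|e^{-\sigma}$. Since $A$ is invariant under conjugation by $G$, we have $(A\F[G])^2=A^2\F[G]$. Extending an invariant ideal from $\F[N]$ to $\F[G]$ multiplies its dimension and codimension by $|G:N|$. Now apply Proposition~\ref{prop:known}(1).
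\end{proof}

\begin{proposition}\label{prop:pnormal}
If $P$ is a normal $p$-subgroup of $G$ of exponent dividing $q=p^e>1$, then
\[\sr(G)\le3|G|\,|P|^{-1/(18q^4\ln q)}.\]
\end{proposition}

\begin{proof}
We may assume $P\ne1$. Let $K\unlhd G$ be the subgroup given by Theorem~\ref{thm:structure}, of order $p^r$, and let $B=\overline{\F}_p[K]$. By the theorems of Jennings and Lazard \cite[Chapters~11--12]{DDMS}, $Y_B$ is distributed as $\sum_{i=1}^r j_iZ_i$. Here the $Z_i$ are independent and uniform on $\{0,\dots,p-1\}$, and each $j\ge1$ occurs $\log_p|K_j:K_{j+1}|$ times among the $j_i$, where
$K_j=\prod_{ap^b\ge j}\gamma_a(K)^{p^b}$.
In particular $1\le j_i\le2eq\cdot p^{e-1}\le eq^2$. Lemma~\ref{lem:normal} applies with
\[\sigma=\frac{(\sum j_i)^2}{18\sum j_i^2}\ge\frac{r}{18eq^2}=\frac{\ln|K|}{18q^2\ln q}\ge\frac{\ln|P|}{18q^4\ln q}.\qedhere\]
\end{proof}

Recall that a \emph{component} of $G$ is a subnormal quasisimple subgroup, and that distinct components commute.

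\begin{proposition}\label{prop:components}
Let $T$ be a nonabelian simple group. If $G$ has exactly $r$ components $Q$ with $Q/Z(Q)\cong T$, then $\sr(G)\le3|G|\exp(-2r/(9|T|^4))$.
\end{proposition}

\begin{proof}
Some prime $p$ divides $|T|$ but not the order of the Schur multiplier of $T$. Indeed, by the tables in \cite[Section~6.1]{GLS}, either the multiplier is a $\{2,3\}$-group, or $T$ is of Lie type and the multiplier has order prime to the defining characteristic. In the first case Burnside's theorem supplies $p\ge5$. Let $\F=\overline{\F}_p$.

Let $Q_1,\dots,Q_r$ be the components in question, with $r\ge1$, and let $N\unlhd G$ be their product. Then $Z=\prod Z(Q_i)$ is a central $p'$-subgroup of $N$, and $N/Z\cong T^r$. The characters $\chi$ of $Z$ decompose $\F[N]$ into algebras $B_\chi$ of dimension $|T|^r$, which $G$ permutes. Let $B_{\chi,i}$ be the summand of $\F[Q_i]$ belonging to $\chi|_{Z(Q_i)}$; it has dimension $|T|$. Multiplication gives a surjective homomorphism $\bigotimes_iB_{\chi,i}\to B_\chi$, which is an isomorphism by dimension.

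No $B_{\chi,i}$ is semisimple. Otherwise its simple modules would be projective $\F[Q_i]$-modules, so their dimensions would be divisible by the $p$-part $|T|_p$. Summing the squares of these dimensions would show that $|T|_p^2$ divides $|T|$.

Over $\F$, the radical of a tensor product is generated by the radicals of its factors. Hence $Y_{B_\chi}$ is distributed as the sum of $r$ independent variables $Y_{B_{\chi,i}}$. Each lies in $[0,|T|]$ and has mean at least $1/|T|$. Lemma~\ref{lem:normal} gives the result.
\end{proof}

\subsection{Proof of the main theorem for bounded exponent (Theorem~\ref{thm:main})}

By the classification, only finitely many simple groups have exponent at most $m$ (see \cite{Jones}). Babai, Cameron, and P\'alfy \cite{BCP} proved that a primitive permutation group of degree $d$ whose nonabelian composition factors have bounded order has order $d^{O(1)}$. These facts have the following routine consequence.

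\begin{lemma}\label{lem:fitting}
If $G$ has exponent at most $m$, Fitting subgroup $F$, and $r$ components, then $\ln|G|=O_m(\ln|F|+r)$.
\end{lemma}

\begin{proof}
Choose $b=b(m)$ so that primitive groups of degree $d$ whose nonabelian composition factors have exponent at most $m$ have order at most $d^b$. Let $E$ be the product of the components. The generalized Fitting subgroup $FE$ satisfies $C_G(FE)\le F$.

Let $V_1,\dots,V_s$ be the factors of a $G$-chief series of $F$, and put $H=C_G(E)\cap\bigcap_iC_G(V_i)$. Then $\gamma_{s+1}(H)$ centralizes both $F$ and $E$, so it lies in $F$. Hence $\gamma_{2s+1}(H)=1$, and $H\le F$. Therefore
\[|G|\le|F|\,|G:C_G(E)|\prod_i|G:C_G(V_i)|.\]
The group $V_i\rtimes(G/C_G(V_i))$ is primitive on $V_i$, so the last product is at most $|F|^b$.

A permutation group of degree $d\ge1$ and exponent at most $m$ has order at most $2^{b(d-1)}$. For primitive groups this follows from $d\le2^{d-1}$. It follows in general by induction on orbits and blocks, since $u$ blocks of size $v$ contribute $u(v-1)+(u-1)=uv-1$. Apply this to the action of $G/C_G(E)$ on the components. The kernel embeds in the product of their automorphism groups, and there are only finitely many possible isomorphism types of component. Thus $\ln|G:C_G(E)|=O_m(r)$.
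\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\sigma>0$ by $\sr(G)=3|G|e^{-\sigma}$. Applying Proposition~\ref{prop:pnormal} to each Sylow subgroup of $F$ gives
\[\ln|F|\le18\sigma\sum_q q^4\ln q\le18\sigma m^4\ln m,\]
where $q$ runs over the maximal prime powers dividing the exponent of $G$. This proves the nilpotent case. In general, Proposition~\ref{prop:components} gives $r\le\frac92\sigma\sum_T|T|^4$, where $T$ runs over the nonabelian simple groups of exponent at most $m$. By Lemma~\ref{lem:fitting}, $\ln|G|=O_m(\sigma)$.
\end{proof}

\section{Ruling out symmetric and alternating groups}

In this section $c$ and $C$ denote positive absolute constants, whose values may change from line to line.

\begin{theorem}[Main theorem for symmetric groups]\label{thm:sym}
For all sufficiently large $n$, the slice rank of $M_{S_n}$ over $\overline{\F}_2$ is at most $n!\,e^{-c\sqrt n}$.
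\end{theorem}

\subsection{A grading of the group algebra}

Encode a partition $\lambda$ by placing particles at the integers $\lambda_i-i$ for $i\ge1$, and let $\eta_y\in\{0,1\}$ record whether $y$ is occupied. Adding a box of content $x$ (column minus row) moves a particle from $x-1$ to $x$. Thus $\eta_{x-1}-\eta_x$ is $1$, $-1$, or $0$ according as $\lambda$ has an addable box of content $x$, a removable one, or neither. Put
\[d_x^-(\lambda)=\sum_{\substack{y<x\\ y\equiv x\ (2)}}(\eta_{y-1}-\eta_y),\qquad d_x^+(\lambda)=\sum_{\substack{y>x\\ y\equiv x\ (2)}}(\eta_{y-1}-\eta_y).\]
A standard tableau $T$ is a chain $\varnothing=\lambda^0\subset\dots\subset\lambda^n$ in which step $j$ adds one box, say of content $x_j$. Its degree in the sense of Brundan, Kleshchev, and Wang \cite{BKW}, for characteristic $2$, is $\deg T=\sum_jd^-_{x_j}(\lambda^{j-1})$.

\begin{theorem}[{\cite{BK1}, \cite[Theorem~4.20]{BK2}; see also \cite{HM}}]\label{thm:grading}
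The algebra $\overline{\F}_2[S_n]$ has a $\Z$-grading with a homogeneous basis indexed by the pairs $(T,T')$ of standard tableaux of size $n$ and equal shape. The element indexed by $(T,T')$ has degree $\deg T+\deg T'$.
\end{theorem}

\begin{proposition}\label{prop:concentration}
For large $n$, a uniformly random such pair satisfies
\[\Pr\big[\,|\deg T+\deg T'-n/2|>n/10\,\big]\le e^{-c\sqrt n}.\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sym}, given Proposition~\ref{prop:concentration}]
Apply Proposition~\ref{prop:known}(1), with $A$ the span of the homogeneous elements of degree at least $n/3$ and $A'$ the span of those of degree at least $2n/3$.
\end{proof}

The proof of Proposition~\ref{prop:concentration} is completed in Section~\ref{sec:concentration}. We begin by separating the part of the degree that depends only on the shape. Let $d=d(\lambda)$ be the number of boxes of even content minus the number of odd content, and let $w(\lambda)=(|\lambda|+d)/2-d^2$. By induction on $|\lambda|$, the sum of $\eta_{y-1}-\eta_y$ is $1-2d$ over even $y$ and $2d$ over odd $y$. Consequently, adding a box of content $x$ changes $w$ by $d_x^-+d_x^+$. If $T$ has shape $\lambda$, then
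\begin{equation}\label{eq:split}
\deg T=\tfrac12w(\lambda)+X(T),\qquad X(T)=\tfrac12\sum_j(d^-_{x_j}-d^+_{x_j})(\lambda^{j-1}).
\end{equation}

Let $L$ be the power of two with $3\sqrt n\le L<6\sqrt n$. Let $\cB$ be the set of partitions that fit in an $L\times L$ square. These are the configurations that agree with $\varnothing$ outside $[-L,L-1]$. For $|x|<L$, define a function on all partitions by
\begin{equation}\label{eq:xi}
\xi_x=\frac12\Big(\sum_{y=x+1}^{L-1}-\sum_{y=-L}^{x-2}\Big)(-1)^{x+y}\big(\eta_y-\tfrac12\big).
\end{equation}
Then $|\xi_x|\le L/2$. On $\cB$ we have $\xi_x=\frac12(d_x^--d_x^+)$; the constant terms cancel because the two ranges have lengths of equal parity. Transposing a partition replaces $\eta_y$ by $1-\eta_{-1-y}$, and hence replaces $\xi_x$ by $-\xi_{-x}$.

\subsection{Fock space}

We recall the standard formalism for Plancherel measure \cite{Okounkov,BOO}. Fock space is the real Hilbert space with an orthonormal basis indexed by the configurations that differ from $\varnothing$ at finitely many sites. The annihilation operators $a_x$ anticommute, and they satisfy $a_xa_y^*+a_y^*a_x=\delta_{xy}$ and $a_x^*a_x=\eta_x$. Put $e_k=|k+\frac12|$ and
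\[F=\sum_xa_x^*a_{x-1},\qquad N=\sum_{k\ge0}e_ka_k^*a_k+\sum_{k<0}e_ka_ka_k^*.\]
On partitions, $F$ adds a box in all possible ways and $N$ multiplies by the size. One has $[F^*,F]=1$ and $[N,F]=F$.

Fix $t\in[1,L]$, and write $J_j$ for the Bessel function value $J_j(2t)$. The orthogonal operator $U=e^{t(F-F^*)}$ satisfies
\begin{equation}\label{eq:fock}
\begin{gathered}
\Omega:=U\varnothing=e^{-t^2/2}e^{tF}\varnothing,\qquad Ua_kU^*=\sum_xJ_{x-k}a_x,\\
H:=UNU^*=N-t(F+F^*)+t^2.
\end{gathered}
\end{equation}
The matrix $(J_{x-k})$ is orthogonal. The squared coefficients of $\Omega$ form the Poissonized Plancherel measure. Under this measure the particles are a determinantal process whose kernel is the orthogonal projection $K(x,y)=\sum_{k<0}J_{x-k}J_{y-k}$. Let $K'$ be the complementary projection.

Set $b_k=Ua_kU^*$ for $k\ge0$, and $b_k=Ua_k^*U^*$ for $k<0$. These operators obey the same anticommutation relations as the $a_k$, and they annihilate $\Omega$. In particular $\|\sum c_kb_k\|^2=\sum c_k^2$. We have $H=\sum e_kb_k^*b_k$, and we put $\cN=\sum b_k^*b_k$. The $b_k^*b_k$ are commuting projections, and any $m$ distinct indices have $\sum e_k\ge m^2/4$. Therefore
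\begin{equation}\label{eq:pauli}
\cN^2\le4H.
\end{equation}
Finally, $a_x=\alpha_x+\beta_x^*$, where
\[\alpha_x=\sum_{k\ge0}J_{x-k}b_k,\qquad\beta_x=\sum_{k<0}J_{x-k}b_k.\]
A superscript $<E$, $\ge E$, or $(E)$ restricts these sums to $e_k<E$, $e_k\ge E$, or $E/2\le e_k<E$, respectively. For a unit vector $\psi$ we write $\ip{A}=\ip{\psi,A\psi}$. Orthogonality of $(J_{x-k})$ gives
\begin{equation}\label{eq:parseval}
\sum_x\big(\|\alpha_x\psi\|^2+\|\beta_x\psi\|^2\big)=\ip{\cN},\qquad
\sum_x\big(\|\alpha_x^{\ge E}\psi\|^2+\|\beta_x^{\ge E}\psi\|^2\big)\le\frac{\ip{H}}{E}.
\end{equation}

\begin{lemma}\label{lem:bessel}
Let $I$ be a finite interval of integers.
\begin{enumerate}
\item If $|I|\le3\ell$ and $E>0$, then $\sum_{x\in I}\sum_{e_k<E}J_{x-k}^2\le C\min(E\sqrt{\ell/t},\,\ell)$.
\item If $t\ge4$ and $|j|,|k|\le t/2$, then $\big|\sum_{x\in I}(-1)^xJ_{x-j}J_{x-k}\big|\le Ct^{-1/2}$.
\end{enumerate}
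\end{lemma}

\begin{proof}
For integers $j$ and real $z\ge2$ one has the uniform bounds $|J_j(z)|\le Cz^{-1/3}$ \cite{Landau} and $\big|z^2-|j^2-\frac14|\big|^{1/4}|J_j(z)|\le C$ \cite{Krasikov}. Together they give
\begin{equation}\label{eq:bessel}
J_j^2\le C\,t^{-1/2}\big(1+\big||j|-2t\big|\big)^{-1/2}.
\end{equation}
Thus $\sum_{x\in I}J_{x-k}^2\le C\sqrt{\ell/t}$ for each $k$. There are at most $4E$ indices with $e_k<E$, and $\sum_kJ_k^2=1$. This proves (1).

For (2), put $u_x=J_{x-j}$, $v_x=(-1)^xJ_{x-k}$, $y_x=2x-j-k$, and $W_x=t(u_{x+1}v_x-u_xv_{x+1})$. The recurrence $t(J_{i-1}+J_{i+1})=iJ_i$ gives
\[y_xu_xv_x=W_x-W_{x-1}.\]
When $|y_x|\le t$, \eqref{eq:bessel} shows that $|u_xv_x|\le C/t$ and $|W_x|,|W_{x-1}|\le C$. For all $x$ it shows that $|W_x|\le C\sqrt t$. Also $\sum_x|W_x|\le2t$, by Cauchy--Schwarz.

The terms with $|y_x|\le\sqrt t$ contribute at most $Ct^{-1/2}$. The remaining terms form at most two intervals, on which we sum $(W_x-W_{x-1})/y_x$ by parts. The preceding bounds show that each boundary term is at most $Ct^{-1/2}$. The rest is at most $C\sum_{|y_x|>\sqrt t}|W_x|/y_x^2\le Ct^{-1/2}$, as one sees by separating $|y_x|\le t$ from $|y_x|>t$.
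\end{proof}

\subsection{Alternating sums}

An \emph{alternating sum} on a finite interval $I$, with shift $s\in\{-1,0,1\}$, is an operator
\[O=\kappa_0\pm\sum_{x\in I}(-1)^xa_x^*a_{x+s},\qquad|\kappa_0|\le1.\]
Its adjoint is an alternating sum on $I+s$ with shift $-s$. Substituting $a_x=\alpha_x+\beta_x^*$ gives $O=\kappa+O^++O^0+O^-$, where $\kappa=\kappa_0\pm\sum_{x\in I}(-1)^xK(x,x+s)$ and
\begin{gather*}
O^+=\pm\sum_{x\in I}(-1)^x\alpha_x^*\beta_{x+s}^*,\qquad O^-=\pm\sum_{x\in I}(-1)^x\beta_x\alpha_{x+s},\\
O^0=\pm\sum_{x\in I}(-1)^x(\alpha_x^*\alpha_{x+s}-\beta_{x+s}^*\beta_x).
\end{gather*}
Note that $(O^+)^*=(O^*)^-$. Since $K(x-1,y-1)-K(x,y)=J_xJ_y$, pairing consecutive terms shows that
\begin{equation}\label{eq:mean}
\Big|\sum_{x\in I}(-1)^xK(x,x+s)\Big|\le2,
\end{equation}
and so $|\kappa|\le3$.

Fix a unit vector $\psi$ with $\ip{H}<\infty$. Let $\bar I$ be $I$ extended by one site at each end, and define
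\begin{gather*}
\nu(O)=\sum_{x\in\bar I}\big(\|\alpha_x\psi\|^2+\|\beta_x\psi\|^2\big),\\
r(O)^2=\nu(O)+\|O^0\psi\|^2+\|O^-\psi\|^2+\|(O^*)^-\psi\|^2.
\end{gather*}
This quantity vanishes when $\psi=\Omega$. The next two lemmas show that it controls the change in correlations from $\Omega$ to $\psi$, and that it is in turn controlled by $\ip{H}$.

\begin{lemma}\label{lem:ordering}
Let $O_1,O_2$ be alternating sums on intervals of length at most $\ell$, where $\ell\ge1$, and let $r_i=r(O_i)$. Then $\|O_i\psi\|^2\le C(\ell+r_i^2)$, and
\[\big|\ip{O_1\psi,O_2\psi}-\ip{O_1\Omega,O_2\Omega}\big|\le C\big(\sqrt\ell\,(r_1+r_2)+r_1^2+r_2^2\big).\]
\end{lemma}

\begin{proof}
Put $P_i=(O_i^+)^*$. The anticommutation relations give
\[[\beta_x\alpha_{x'},\alpha_{y'}^*\beta_y^*]=K(x,y)K'(x',y')-K'(x',y')\beta_y^*\beta_x-K(x,y)\alpha_{y'}^*\alpha_{x'}.\]
Sum this identity to compute $[P_1,P_2^*]$. Both $K$ and $K'$ have operator norm at most $1$. Hence the scalar terms add up to a number $\kappa_{12}$, independent of $\psi$, with $|\kappa_{12}|\le\ell$, and the other terms have expectation at most $2\sqrt{\nu(O_1)\nu(O_2)}$ in absolute value. Since $|\ip{P_2\psi,P_1\psi}|\le r_1r_2$, we obtain
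\[\big|\ip{O_1^+\psi,O_2^+\psi}-\kappa_{12}\big|\le3r_1r_2.\]
The case $O_1=O_2$ bounds $\|O_i^+\psi\|$ and proves the first assertion.

Now expand $\ip{O_1\psi,O_2\psi}$. We have $|\ip{O_i^+}|=|\ip{P_i}|\le r_i$ and $\|(O_i^0+O_i^-)\psi\|\le2r_i$. The inner product therefore equals $\kappa_1\kappa_2+\kappa_{12}$ up to the stated error, where $\kappa_i$ is the scalar part of $O_i$. For $\Omega$ the error is zero.
\end{proof}

From now on put $\Lambda=L/t\ge1$ and $\cE=\ip{H}+\sqrt L$.

\begin{lemma}\label{lem:energy}
Let $1\le\ell\le2L$ and $z=\ell/(2L)$. Let $O_I$ be alternating sums with a common shift, on at most $1/z$ disjoint intervals $I$ of length at most $\ell$. Then
\[\sum_Ir(O_I)^2\le C\Lambda z^{1/4}\cE.\]
\end{lemma}

\begin{proof}
Put $\rho=\sqrt{\ell/t}=\sqrt{2\Lambda z}$. Each site lies in at most three of the $\bar I$. By \eqref{eq:pauli} and \eqref{eq:parseval},
\[\sum_I\nu(O_I)\le3\ip{\cN}\le6\sqrt{\cE}\le6L^{-1/4}\cE\le Cz^{1/4}\cE.\]

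\emph{The terms $O^0$.} We treat $D=\sum_{x\in I}(-1)^x\alpha_x^*\alpha_{x+s}$; the part involving $\beta$ is handled in the same way. In $D^*D$, substitute $\alpha_x\alpha_y^*=K'(x,y)-\alpha_y^*\alpha_x$. Cauchy--Schwarz then gives
\[\|D\psi\|^2\le\nu(O_I)+\sum_{x,y\in\bar I}\|\alpha_x\alpha_y\psi\|^2.\]
It suffices to prove that
\begin{equation}\label{eq:pairs}
\sum_I\sum_{x,y\in\bar I}\|\alpha_x\alpha_y\psi\|^2\le C\sqrt\rho\,\ip{H}.
\end{equation}
Both sides are additive over the eigenspaces of $\cN$, so we may assume that $\cN\psi=m\psi$ with $m\ge2$. Write $\alpha_x\alpha_y=\alpha_x^{<E}\alpha_y-\alpha_y\alpha_x^{\ge E}$. By Lemma~\ref{lem:bessel}(1) and \eqref{eq:parseval}, the left side of \eqref{eq:pairs} is at most $Cm(\rho E+\ip{H}/E)$. Take $E=\sqrt{\ip{H}/\rho}$ and use $m\le2\sqrt{\ip{H}}$.

\emph{The terms $O^-$.} Up to sign, $O_I^-$ is the norm-convergent sum over $E=1,2,4,\dots$ of the operators
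\[R_{I,E}=\sum_{x\in I}(-1)^x\big(\beta_x^{<E}\alpha_{x+s}^{(E)}-\alpha_{x+s}^{<E/2}\beta_x^{(E)}\big).\]
Let $\Sigma_E=\sum_I\|R_{I,E}\psi\|^2$. Apply Cauchy--Schwarz in $x$, bounding the left factors in operator norm by Lemma~\ref{lem:bessel}(1) and the right factors by \eqref{eq:parseval}. This gives
\begin{equation}\label{eq:first}
\Sigma_E\le C\min(\rho,\ell/E)\,\cE.
\end{equation}

When $E\le t/4$ we can also use the alternating sign. The operator $R_{I,E}$ is a linear combination of products $b_jb_k$ with $e_j<E$ and $E/2\le e_k<E$. By Lemma~\ref{lem:bessel}(2), its coefficients are at most $Ct^{-1/2}$ in absolute value. Summing first over $j$, we get
\[\|R_{I,E}\psi\|\le C\sqrt{E/t}\sum_{E/2\le e_k<E}\|b_k\psi\|\le C\sqrt{E\cE/t}.\]
There are at most $1/z$ intervals, so
\begin{equation}\label{eq:second}
\Sigma_E\le\frac{CE}{zt}\,\cE\qquad(E\le t/4).
\end{equation}

By \eqref{eq:second}, the values $E\le z^2t/4$ contribute at most $C\sqrt{z\cE}$ to $\sum_E\sqrt{\Sigma_E}$. By \eqref{eq:first}, so do the values $E\ge L$. There are at most $C\ln(2\Lambda/z)$ other values, and by \eqref{eq:first} each contributes at most $C(\Lambda z)^{1/4}\sqrt{\cE}$. Hence
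\[\Big(\sum_I\|O_I^-\psi\|^2\Big)^{1/2}\le\sum_E\sqrt{\Sigma_E}\le C\Lambda^{1/2}z^{1/8}\sqrt{\cE}.\]
The same argument applies to the family $O_I^*$, which completes the proof.
\end{proof}

\subsection{Proof of the concentration inequality (Proposition~\ref{prop:concentration})}\label{sec:concentration}

Regard $\xi_x$ as a diagonal operator. It commutes with $a_x^*a_{x-1}$, because \eqref{eq:xi} omits the sites $x-1$ and $x$. For a small constant $\ep\in(0,1]$ and $\theta=\pm\ep/L$, put
\[F_\theta=\sum_{|x|<L}a_x^*a_{x-1}e^{\theta\xi_x},\qquad Z(t)=\|e^{tF_\theta}\varnothing\|^2.\]
Let $F_0$ be the same operator with $\theta=0$. The operator $F_\theta$ preserves the span of $\cB$, and expanding the exponential gives
\begin{equation}\label{eq:Z}
Z(t)=\sum_{\lambda\in\cB}\frac{t^{2|\lambda|}}{|\lambda|!^2}\sum_{T,T'\text{ of shape }\lambda}e^{\theta(X(T)+X(T'))}.
\end{equation}

\begin{lemma}\label{lem:moment}
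If $\ep$ is sufficiently small, then $\ln Z(\sqrt n)\le n+C\ep^2\sqrt n+Cn^{1/4}\ln n$ for all $n\ge2$, with $C$ independent of $\ep$.
\end{lemma}

\begin{proof}
Fix $t\in[1,\sqrt n]$, and take $\psi=Z(t)^{-1/2}e^{tF_\theta}\varnothing$. This unit vector is supported on the finite set $\cB$, so $\ip{H}<\infty$ and $\ip{F}=\ip{F_0}$. We have $N\psi=tF_\theta\psi$ and $(\ln Z)'(t)=2\ip{F_\theta}$. Thus \eqref{eq:fock} gives
\begin{equation}\label{eq:derivative}
\tfrac t2(\ln Z)'(t)=t^2-\ip{H}+2t\ip{F_\theta-F_0}.
\end{equation}
We will show that the last term is at most $\cE+C\ep^2t$.

For $|u|\le1$ we have $e^u=1+u+u^2g(u)$ with $|g(u)|\le1$. Since $\xi_x$ commutes with the contraction $a_x^*a_{x-1}$, it follows that
\[\ip{F_\theta-F_0}\le\theta\ip{Q}+\theta^2\sum_{|x|<L}\|\xi_x\psi\|^2,\qquad Q=\sum_{|x|<L}a_x^*a_{x-1}\xi_x.\]
Each $2\xi_x$ is a sum of two alternating sums. Lemmas~\ref{lem:ordering} and~\ref{lem:energy}, with $\ell=2L$, give $\|\xi_x\psi\|^2\le C(L+\Lambda\cE)$.

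To bound $\ip{Q}$, insert \eqref{eq:xi}. This expresses $2Q$ as the difference of two sums of the products
\[(-1)^xa_x^*a_{x-1}\cdot(-1)^y(\eta_y-\tfrac12),\]
one over pairs with $x<y$ and one over pairs with $y<x-1$. Bisect $[-L,L-1]$ repeatedly. In the first sum, group the pairs according to the bisection that separates $x$ from $y$; in the second, do the same with $x-1$ and $y$. Each group has the form $O_1^*O_2$ for alternating sums $O_1,O_2$. For each $\ell=1,2,4,\dots,L$, either sum has at most $L/\ell$ groups at that scale, and both the $O_1$ and the $O_2$ form families as in Lemma~\ref{lem:energy}. By the two lemmas and Cauchy--Schwarz,
\[\big|\ip{Q}-\ip{\Omega,Q\Omega}\big|\le C\sum_\ell\Big(\sqrt{L\Lambda(\ell/L)^{1/4}\cE}+\Lambda(\ell/L)^{1/4}\cE\Big)\le C\big(\sqrt{L\Lambda\cE}+\Lambda\cE\big).\]
Transposition of partitions fixes $\Omega$ and conjugates $Q$ to $-Q$. Hence $\ip{\Omega,Q\Omega}=0$.

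Since $t|\theta|=\ep/\Lambda$, these estimates give
\[2t\ip{F_\theta-F_0}\le C\ep\big(\sqrt{t\cE}+\cE\big)+C\ep^2(t+\cE).\]
For sufficiently small $\ep$, the arithmetic--geometric mean inequality bounds this by $\cE+C\ep^2t$. Then \eqref{eq:derivative} becomes
\[(\ln Z)'(t)\le2t+2\sqrt L/t+C\ep^2.\]
There are $j!$ pairs of tableaux of size $j$ and equal shape, and $|\theta X(T)|\le j/2$ when the shape is in $\cB$. So $Z(1)\le\sum_je^j/j!=e^e$. Integrating from $1$ to $\sqrt n$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:concentration}]
Let $\lambda$ be the shape of the random pair. We exclude three events.

First, by Schensted's theorem, the first row and first column of $\lambda$ are distributed as the longest increasing and decreasing subsequences of a random permutation. Therefore
\[\Pr[\lambda\notin\cB]\le\frac{2}{L!}\binom nL\le2\Big(\frac{e^2n}{L^2}\Big)^L\le2\Big(\frac{e^2}{9}\Big)^{3\sqrt n}.\]

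Second, keep only the terms with $|\lambda|=n$ in \eqref{eq:Z}, and use $n^n/n!\ge e^{n-1}/\sqrt n$. Lemma~\ref{lem:moment} and Markov's inequality, for both signs of $\theta$, give
\[\Pr\big[\lambda\in\cB,\ |X(T)+X(T')|\ge n/20\big]\le\exp\Big(-\frac{\ep\sqrt n}{120}+C\ep^2\sqrt n+o(\sqrt n)\Big).\]
This is at most $e^{-c\sqrt n}$ for a small fixed $\ep$ and large $n$.

Third, let $Y$ and $Y'$ count the occupied even and odd sites in $[-L,L-1]$. On $\cB$ we have $2d(\lambda)=Y-Y'$. Consider the Poissonized measure with $t=\sqrt n$. In a determinantal process with a symmetric kernel, the number of particles in a set of $L$ sites is distributed as a sum of $L$ independent Bernoulli variables \cite[Theorem~7]{HKPV}. The means of $Y$ and $Y'$ differ by at most $2$, by \eqref{eq:mean}. Hoeffding's inequality, applied to each, shows that $|Y-Y'|\ge2\sqrt n/5$ with probability at most $e^{-c\sqrt n}$. Conditioning on $|\lambda|=n$ gives our distribution of shapes and costs a factor of at most $e\sqrt n$.

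Outside these events $|d(\lambda)|<\sqrt n/5$, and so $|w(\lambda)-n/2|\le n/20$ for large $n$. The proposition follows from \eqref{eq:split}.
\end{proof}

\subsection{The barrier for STPP constructions}

We now combine the two main theorems.

\begin{corollary}\label{cor:omega}
For each $m$ there is $\delta>0$ with the following property. Let $G$ be a direct product of a group of exponent at most $m$ and any number of symmetric and alternating groups. Then every STPP construction in $G$ satisfies \eqref{eq:stpp} for all $\tau\in[2,2+\delta]$, and so cannot prove $\omega<2+\delta$.
\end{corollary}

\begin{proof}
We first find $\delta\in(0,1)$ such that all these groups satisfy
\begin{equation}\label{eq:classes}
\sr(G)\le3|G|\,k(G)^{-\delta}.
\end{equation}
The tensor $M_{A_n}$ is a restriction of $M_{S_n}$. So for large $n$, both $S_n$ and $A_n$ have slice rank over $\overline{\F}_2$ at most $2e^{-c\sqrt n}$ times their order. Both have at most $2e^{3\sqrt n}$ conjugacy classes. Write $G=G_0\times G_1$, where $G_1$ collects the symmetric and alternating factors of degree above a large absolute constant. Lemma~\ref{lem:product} proves \eqref{eq:classes} for $G_1$. The exponent of $G_0$ is bounded in terms of $m$, and $k(G_0)\le|G_0|$, so Theorem~\ref{thm:main} proves it for $G_0$. For some $i$ we have $k(G_i)\ge k(G)^{1/2}$. Since $\sr(G)\le|G_{1-i}|\sr(G_i)$, we obtain \eqref{eq:classes} after halving $\delta$.

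Now fix an STPP construction, and put $v_i=|S_i||T_i||U_i|$ and $k=k(G)$. By the definition of the STPP, $M_G$ restricts to $\bigoplus_i\ip{|S_i|,|T_i|,|U_i|}$ over every field. Given nonnegative integers $N_i$ with sum $N$, let $D=N!/\prod N_i!$ and $v=\prod v_i^{N_i}$. Then $M_{G^N}$ restricts to $D$ copies of one matrix multiplication tensor whose three dimensions have product $v$. By cyclic symmetry, $M_{G^{3N}}$ restricts to $D^3$ copies of $\ip{v,v,v}$. Proposition~\ref{prop:known}(2) and \eqref{eq:classes}, applied to $G^{3N}$, give
\[Dv^{2/3}\le3^{1/3}(|G|k^{-\delta})^N.\]
Sum over the polynomially many choices of $(N_i)$, take $N$th roots, and let $N\to\infty$. This gives $\sum_iv_i^{2/3}\le|G|k^{-\delta}$. For $2\le\tau\le2/(1-\delta)$, a range containing $[2,2+\delta]$, we conclude that
\[\sum_iv_i^{\tau/3}\le(|G|k^{-\delta})^{\tau/2}\le k\,(|G|/k)^{\tau/2}\le\sum_jd_j^\tau.\]
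As in \cite{BCGPU}, the last step is convexity together with $\sum d_j^2=|G|$.
\end{proof}

In particular, the groups $S_n\times S_n$, suggested in \cite{BCCGU} as a way around the Young subgroup barrier, cannot give $\omega=2$. Together with \cite{BCGPU} for groups of Lie type and \cite{CU} for abelian groups, the corollary also shows that no family of finite simple groups gives $\omega=2$ through constructions with a single triple.

\section{Future directions}

We have not determined the best dependence of $\ep(m)$ on $m$. Cyclic groups show that $\ep(m)\le\ln3/\ln m$ in Theorem~\ref{thm:main}, while our bound for nilpotent groups is inverse polynomial in $m$. Is $1/\log m$ the correct order? Groups of growing exponent, including products of large cyclic groups, remain candidates for STPP constructions.

We also do not know whether Theorem~\ref{thm:sym} is sharp. The grading we used has negative degrees and is nontrivial even on some semisimple blocks, so the radical filtration might be more concentrated. Is the slice rank of $S_n$ at most $n!/e^{\Omega(n)}$? By the proof of Corollary~\ref{cor:omega}, this would show that large symmetric groups cannot even give $\omega<3$.

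\end{document}
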